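\documentclass[a4paper,12pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}

\def\R{\mathbb R}
\def\C{\mathbb C}
\def\F{\mathcal F}
\def\M{\mathcal M}
\def\LL{\mathcal L}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\Res}{Res}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{corollary}{Corollary}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}

\begin{document}

\begin{center}
{\LARGE\bf The dimension of the space of plane foliations with a center}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We show that the real plane vector fields of degree $d\geq 2$ with a nondegenerate center form a set of codimension $d(d+1)/2$ or $d(d+1)/2-1$. Thus, up to one dimension, no family of real centers is larger than the Hamiltonian family. Over the complex numbers, every irreducible component of the center set has codimension at least $\lfloor (d+1)^2/4\rfloor$.
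\end{abstract}

\section{Introduction}

How many conditions does a center impose on a plane vector field of degree $d$? We study this quantitative form of Poincar\'e's center-focus problem. For $d\geq 2$ let
$$
\F(d)=\{P\,dx+Q\,dy \mid P,Q\in\C[x,y],\ \deg P,\deg Q\leq d\},
$$
a vector space of dimension $(d+1)(d+2)$. A form $\omega\in\F(d)$ has a \emph{center} at $p$ if near $p$ it equals $U\,dH$, where $U,H$ are analytic, $U(p)\neq0$, and $p$ is a Morse critical point of $H$. The \emph{center set} $\M(d)$ is the Zariski closure of the set of forms with a center. Inside the space $\F_\R(d)$ of real forms, let $\M_\R(d)$ consist of those for which $p$ and $H$ can be taken real, with a definite Hessian. These are the nondegenerate centers of the classical theory.

The irreducible components of $\M(d)$ have been classified only for $d=2$, by Dulac \cite{Du}. For $d=3$ there are long lists of families \cite{Zo}, and experiments over finite fields \cite{Bo,BK}. In higher degree, the work has concentrated on particular families. Ilyashenko \cite{Il} showed that the Hamiltonian forms $dH$ make up a component, whose codimension is $d(d+1)/2$. Movasati \cite{Mo} and Zare \cite{Za} showed that the logarithmic foliations and certain pull-back foliations make up components too. The reversible family is studied in \cite{JLR}. Gavrilov and Movasati \cite{GM} found smooth points of $\M(d)$ on a logarithmic component.

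None of these results limits the size of the components which are still unknown. The linear parts of the focal values give a lower bound of order $d$ for their codimension, and we know of no earlier bound growing faster than linearly. Our main result is the following.

\begin{theorem}\label{real}
For every $d\geq2$, the codimension of the semialgebraic set $\M_\R(d)$ in $\F_\R(d)$ satisfies
$$
\frac{d(d+1)}2-1\ \leq\ \codim\M_\R(d)\ \leq\ \frac{d(d+1)}2 .
$$
\end{theorem}

In the complex case we call a component \emph{symmetric} if, once its members are put in normal form, it is preserved by the exchange of the two separatrices, possibly followed by complex conjugation (Definition \ref{sym}).

\begin{theorem}\label{complex}
Every irreducible component $\LL$ of $\M(d)$ satisfies
$$
\codim\LL\ \geq\ \left\lfloor\frac{(d+1)^2}{4}\right\rfloor .
$$
If $\LL$ is symmetric, then $\codim\LL\geq d(d+1)/2-1$.
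\end{theorem}

These are analogues, for the center set, of the bound of Green and Voisin \cite{Gr,Vo} on the codimension of the components of the Noether--Lefschetz locus. One consequence is that about $d^2/4$ complex limit cycles can be made to bifurcate from \emph{every} center of degree $d$ (Corollary \ref{cycles}). Two points are left open. We do not decide between the two values in Theorem \ref{real}, and we do not know whether symmetry is needed for the stronger bound in Theorem \ref{complex}.

The starting point is an observation in the introduction of \cite{GM}: a large component must meet a logarithmic one, so a local study has global consequences. The difficulty is that the intersection may consist of very degenerate foliations. We therefore work along a family which can be controlled at all of its points, namely the foliations with a first integral
$$
\frac{xy}{G(x,y)^2},\qquad G(0,0)=1,\quad \deg G\leq d-1 .
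$$
As in \cite{Il,Mo,GM}, we use the first Melnikov function. For this family, its Taylor coefficients turn out to contain the differentials of the constant terms of the powers of $G^2/xy$. By a theorem of Duistermaat and van der Kallen \cite{DK}, these constant terms vanish simultaneously on just two linear spaces, which meet in one point. Grothendieck's connectedness theorem then forces a large family of centers to meet exactly one of the two spaces nontrivially. A real family cannot do so, because conjugation exchanges them.

A link between \cite{DK} and the center problem for Abel equations appears in Pakovich's work \cite{Pa}. Connectedness is applied to degenerations of an irreducible variety, in a different setting, in \cite{KS}.

Section \ref{normal} fixes the normal form. In Section \ref{melnikov} we compute the Melnikov functionals, and in Section \ref{constant} we study the constant terms. Section \ref{limit} describes the degeneration of an arbitrary family of centers. The two theorems are proved in Section \ref{proofs}, and Section \ref{examples} discusses their sharpness.

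\section{Normal form and focal values}\label{normal}

Put $\omega_0=d(xy)$. Let $A\subset\F(d)$ be the space of forms whose coefficients vanish to order at least two at the origin, and let
$$
M=\{\eta\in A\mid \omega_0+\eta \text{ has a center at the origin}\}.
$$

We recall the focal values, since we need their linear parts. Let $\theta$ be a germ of a holomorphic one-form in coordinates $(X,Y)$, with coefficients of order at least two. There are unique constants $L_k(\theta)$ and a unique formal series $F$ of order at least three, containing no power of $XY$, such that
\begin{equation}\label{focal}
d(XY+F)\wedge\bigl(d(XY)+\theta\bigr)=\sum_{k\geq1}L_k(\theta)\,(XY)^{k+1}\,dX\wedge dY .
\end{equation}
They are found degree by degree from the identity
$$
d(X^iY^j)\wedge d(XY)=(i-j)X^iY^j\,dX\wedge dY .
$$
The $L_k$ and the coefficients of $F$ are polynomials without constant term in the Taylor coefficients of $\theta$. Hence $dF\wedge\theta$ is at least quadratic in $\theta$, and
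\begin{equation}\label{linear}
L_k(\varepsilon\theta)=\varepsilon\,\Res\frac{d(XY)\wedge\theta}{(XY)^{k+2}}+O(\varepsilon^2).
\end{equation}
Here $\Res$ is $(2\pi i)^{-2}$ times the integral over a small torus $|X|=|Y|=r$. It is classical that $d(XY)+\theta$ has a center at the origin if and only if all the $L_k(\theta)$ vanish, see \cite{MM} and \cite[Sections 11 and 13]{IY}. In particular $M$ is an algebraic set.

The group $\Gamma=\mathrm{Aff}(\C^2)\times\C^*$, of dimension $7$, acts on $\F(d)$ by changes of coordinates and multiplication by constants. The forms with a center make up the set $\Gamma\cdot(\omega_0+M)$. The two-dimensional subgroup
\begin{equation}\label{torus}
\omega\longmapsto (st)^{-1}\,\phi_{s,t}^*\,\omega,\qquad \phi_{s,t}(x,y)=(sx,ty),
\end{equation}
fixes $\omega_0$ and preserves each irreducible component of $M$. So every component $\LL$ of $\M(d)$ is the closure of $\Gamma\cdot(\omega_0+V)$ for some component $V$ of $M$, and
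\begin{equation}\label{five}
\dim\LL\leq\dim V+5 .
\end{equation}

For $s=t$ we write the action \eqref{torus} as $\eta\mapsto s*\eta$. It multiplies a form with homogeneous coefficients of degree $k$ by $s^{k-1}$, so its weights on $A$ are positive. By a \emph{cone} we mean a nonempty closed algebraic subset of a vector space which is invariant under a given linear action of $\C^*$ with positive weights. A cone contains the origin, and its irreducible components are cones. The set $M$ is a cone.

Let $\sigma:A\to A$ be induced by the exchange of $x$ and $y$. Let $\tau$ be $\sigma$ followed by complex conjugation of the coefficients. Both maps preserve $M$.

\begin{definition}\label{sym}
A cone $V\subset M$ is \emph{symmetric} if $\sigma V=V$ or $\tau V=V$. A component $\LL$ of $\M(d)$ is symmetric if the component $V$ in \eqref{five} can be chosen symmetric.
\end{definition}

\section{Foliations with the first integral $xy/G^2$}\label{melnikov}

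Let $E$ be the space of polynomials $g\in\C[x,y]$ of degree at most $d-1$ with $g(0,0)=0$. Its dimension is
$$
q=\frac{d(d+1)}2-1 .
$$
For $g\in E$ we always write $G=1+g$, and we put $u=xy$. The form
$$
\omega_g=G^3\,d\!\left(\frac{u}{G^2}\right)=G\,du-2u\,dG=\omega_0+\eta_g,\qquad \eta_g=g\,du-2u\,dg,
$$
has a center at the origin, so $\eta_g\in M$. The map $g\mapsto\eta_g$ is linear, and for $g=x^iy^j$ it gives
$$
\eta_g=x^iy^j\bigl((1-2i)\,y\,dx+(1-2j)\,x\,dy\bigr).
$$
Since $1-2i\neq0$, this map is injective, and its image is a complement in $A$ of
$$
B=\{P\,dx+Q\,dy\in A\mid P \text{ depends only on } x\}.
$$
We identify $E$ with its image, so that $A=E\oplus B$. Both summands are invariant under the action $*$, and $s*g=g(sx,sy)$. We put
$$
h=\dim B=\frac{(d+2)(d+3)}2-6 .
$$
Note that $h+5$ is the dimension of the space of Hamiltonian forms in $\F(d)$, and
\begin{equation}\label{count}
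\dim\F(d)-(h+5)=\frac{d(d+1)}2 .
\end{equation}

Write $[x^ky^k]\,p$ for the coefficient of $x^ky^k$ in a polynomial $p$. For $k\geq1$ we define a polynomial function on $E$ by
\begin{equation}\label{beta}
\beta_k(g)=[x^ky^k]\,G^{2k}.
\end{equation}
This is the constant term of $(G^2/xy)^k$, and it is homogeneous of weight $2k$. We also define a linear map
$$
J:E\to B,\qquad J(x^iy^j)=\frac{x^{i+1}y^j}{2i-1}\,dy .
$$

\begin{proposition}\label{mel}
There are polynomials $\ell_k(g,\eta,\varepsilon)$ on $E\times B\times\C$, for $k\geq1$, with the following properties.
\begin{enumerate}
\item If $\varepsilon\neq0$ and $\eta_g+\varepsilon\eta\in M$, then $\ell_k(g,\eta,\varepsilon)=0$.
\item The function $m_k(g,\eta)=\ell_k(g,\eta,0)$ is linear in $\eta$, and for all $g,p\in E$
\begin{equation}\label{key}
2k(2k-1)\,m_k(g,Jp)=(D_g\beta_k)(p),
\end{equation}
where $D_g\beta_k$ is the differential of $\beta_k$ at $g$.
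\end{enumerate}
\end{proposition}

\begin{proof}
Use the local coordinates $X=x/G$, $Y=y/G$, and put $\theta=\eta/G^3$. Then
$$
G^{-3}(\omega_g+\varepsilon\eta)=d(XY)+\varepsilon\theta .
$$
The change of coordinates is tangent to the identity. So the Taylor coefficients of $\theta$ in $(X,Y)$ are polynomial in $g$ and linear in $\eta$. Therefore $\ell_k=L_k(\varepsilon\theta)/\varepsilon$ is a polynomial, and it has the first property.

The small tori $|X|=|Y|=r$ and $|x|=|y|=r$ are homotopic in the complement of the axes. We may thus compute the residue \eqref{linear} in the coordinates $(x,y)$:
$$
m_k(g,\eta)=\Res\Omega_k,\qquad \Omega_k=\frac{G^{2k-2}}{u^{k+2}}\,(G\,du-2u\,dG)\wedge\eta .
$$
A direct differentiation gives
$$
(2k-1)\,\Omega_k+2\,d\!\left(\frac{G^{2k-1}}{u^{k+1}}\,\eta\right)
=\frac{G^{2k-1}}{u^{k+2}}\,\bigl(2u\,d\eta-3\,du\wedge\eta\bigr),
$$
and the exact form has zero residue. For $\eta=x^{i+1}y^j\,dy$ we have
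$$
2u\,d\eta-3\,du\wedge\eta=(2i-1)\,u\,x^iy^j\,dx\wedge dy .
$$
Hence $(2k-1)\,m_k(g,Jp)=[x^ky^k]\,(p\,G^{2k-1})$. By \eqref{beta}, the right-hand side equals $(D_g\beta_k)(p)/2k$.
\end{proof}

\begin{remark}
Up to nonzero constant factors, the $m_k(g,\eta)$ are the Taylor coefficients of the Melnikov integral $\oint\eta/G^3$ over the vanishing cycle of $xy/G^2$. What matters below is that \eqref{key} holds for every $g$, however singular or non-reduced the curve $G=0$ may be.
\end{remark}

\section{Constant terms and connectedness}\label{constant}

We use two known theorems. The Newton polytope of a Laurent polynomial is the convex hull of the exponents of its monomials.

\begin{theorem}[Duistermaat--van der Kallen \cite{DK}]\label{dk}
Let $\varphi$ be a complex Laurent polynomial in several variables. If the origin belongs to the Newton polytope of $\varphi$, then $\varphi^k$ has a nonzero constant term for some $k\geq1$.
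\end{theorem}

\begin{theorem}[Grothendieck]\label{conn}
Let $S$ be an irreducible cone, and let $S_0\subset S$ be the set of common zeros of $r$ weighted homogeneous polynomials of positive weight. Suppose that $S_0=S_1\cup S_2$, where $S_1$ and $S_2$ are cones different from $S_0$. Then
$$
\dim(S_1\cap S_2)\geq\dim S-r-1 .
$$
\end{theorem}

This is the connectedness theorem for complete local rings \cite[Expos\'e XIII, Th\'eor\`eme 2.1]{SGA}, see also \cite[Section 3.1]{FOV}, applied to the completed local ring of $S$ at the origin. That ring is a domain: its elements are infinite sums of homogeneous elements of the graded domain $\C[S]$, and their lowest terms multiply.

Let $E^+\subset E$ be spanned by the monomials $x^iy^j$ with $i>j$, and $E^-$ by those with $i<j$. Then
\begin{equation}\label{sides}
E^+\cap E^-=\{0\},\qquad \dim E^\pm=\sum_{k=1}^{d-1}\left\lceil\frac k2\right\rceil=\left\lfloor\frac{d^2}4\right\rfloor .
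\end{equation}
Each of the maps $\sigma$ and $\tau$ exchanges $E^+$ and $E^-$.

\begin{proposition}\label{null}
The set of common zeros of all the $\beta_k$ is $N=E^+\cup E^-$.
\end{proposition}

\begin{proof}
If $g\in E^+$, then every nonconstant monomial $x^iy^j$ of $G^{2k}$ has $i>j$, so $\beta_k(g)=0$. The same argument applies to $E^-$.

Suppose that $g\notin N$. Then either $g$ contains a monomial with $i=j$, or it contains one monomial with $i>j$ and another with $i<j$. In both cases the Newton polygon of $g$ contains a point $(t,t)$. Every monomial of $g$ has $i+j\geq1$, so $t\geq\frac12$.

The Newton polygon of $G=1+g$ contains $(0,0)$ and $(t,t)$, hence also $(\frac12,\frac12)$. The Newton polygon of $G^2$ is twice that of $G$. So the Newton polygon of $G^2/xy$ contains the origin, and Theorem \ref{dk} gives a $k$ with $\beta_k(g)\neq0$.
\end{proof}

By the Hilbert basis theorem we can fix $K$ such that the map
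$$
\beta=(\beta_1,\dots,\beta_K):E\to\C^K
$$
satisfies $\beta^{-1}(0)=N$. For an irreducible cone $Z\subset E$ we put
$$
e(Z)=\dim Z-\dim\overline{\beta(Z)} .
$$
This is the dimension of a general fiber of the restriction of $\beta$ to $Z$.

\begin{proposition}\label{fiber}
Let $Z\subset E$ be an irreducible cone.
\begin{enumerate}
\item We have $e(Z)\leq\dim(Z\cap N)\leq\lfloor d^2/4\rfloor$.
\item If $e(Z)\geq2$, then $Z\cap N$ is contained in exactly one of $E^+$ and $E^-$.
\end{enumerate}
\end{proposition}

\begin{proof}
The restrictions of $\beta_1,\dots,\beta_K$ to $Z$ generate a graded algebra $R$ of dimension $b=\dim Z-e(Z)$. By graded Noether normalization, $R$ is finite over a subalgebra generated by $b$ homogeneous elements of positive weight. These elements have the same common zeros on $Z$ as $\beta_1,\dots,\beta_K$. So $Z\cap N$ is cut out in $Z$ by $b$ homogeneous equations, and $\dim(Z\cap N)\geq e(Z)$. The upper bound follows from \eqref{sides}.

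Now let $e(Z)\geq2$. Then $Z\cap N\neq\{0\}$, so it cannot lie in both $E^+$ and $E^-$. Suppose that it lies in neither. Theorem \ref{conn}, with $S=Z$, $S_1=Z\cap E^+$ and $S_2=Z\cap E^-$, gives
$$
0=\dim(S_1\cap S_2)\geq e(Z)-1\geq1,
$$
a contradiction.
\end{proof}

\section{Degeneration of a family of centers}\label{limit}

Let $V\subset M$ be an irreducible cone of dimension $D$. We degenerate it to the normal cone of $V\cap E$ in $V$, see \cite[Chapter 5]{Fu}. Explicitly, let $W\subset E\times B\times\C$ be the Zariski closure of
$$
\{(g,\eta,\varepsilon)\mid\varepsilon\neq0,\ \ \eta_g+\varepsilon\eta\in V\}.
$$
The displayed set is isomorphic to $V\times\C^*$. Hence $W$ is irreducible, of dimension $D+1$. It is invariant under the action
$$
(g,\eta,\varepsilon)\longmapsto\bigl(s^2*g,\ \ s^{-1}(s^2*\eta),\ \ s\varepsilon\bigr),
$$
in which $s^{-1}$ acts by scalar multiplication. The weights of this action have the form $2w$, $2w-1$ and $1$, with $w\geq1$. So $W$ is a cone. The set
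$$
C=W\cap\{\varepsilon=0\}\subset E\times B
$$
is a cone as well, and all its irreducible components have dimension $D$.

Let $\pi:E\times B\to E$ be the projection. The relation $\eta_g+\varepsilon\eta\in V$ holds on all of $W$, and $W$ contains $(V\cap E)\times\{0\}\times\C$. Therefore
\begin{equation}\label{image}
\pi(C)=V\cap E .
\end{equation}
By Proposition \ref{mel} the polynomials $\ell_k$ vanish on $W$, so
\begin{equation}\label{vanish}
m_k(g,\eta)=0\qquad\text{for all }(g,\eta)\in C\text{ and }k\geq1 .
\end{equation}

\begin{proposition}\label{ineq}
Let $Y\subset C$ be an irreducible cone, and let $Z=\overline{\pi(Y)}$. Then
$$
\dim Y\leq h+e(Z).
$$
\end{proposition}

\begin{proof}
The set $Z$ is an irreducible cone in $E$. Put $b=\dim Z-e(Z)$ and choose a general point $g\in Z$. The fiber of $Y$ over $g$ has dimension $\dim Y-\dim Z$. By generic smoothness, $D_g\beta$ has rank $b$ on the tangent space $T_gZ$.

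By \eqref{key}, the linear map
$$
B\to\C^K,\qquad \eta\mapsto\bigl(m_1(g,\eta),\dots,m_K(g,\eta)\bigr),
$$
has rank $b$ on the subspace $J(T_gZ)$. So its kernel has dimension at most $h-b$. By \eqref{vanish}, this kernel contains the fiber of $Y$ over $g$. Thus $\dim Y-\dim Z\leq h-b$.
\end{proof}

\begin{theorem}\label{dich}
Let $V\subset M$ be an irreducible cone.
\begin{enumerate}
\item We have $\dim V\leq h+\lfloor d^2/4\rfloor$.
\item If $\dim V\geq h+2$, then exactly one of $V\cap E^+$ and $V\cap E^-$ is different from $\{0\}$.
\item If $V$ is symmetric, then $\dim V\leq h+1$.
\end{enumerate}
\end{theorem}

\begin{proof}
Let $Y_1,\dots,Y_m$ be the irreducible components of $C$, and put $Z_i=\overline{\pi(Y_i)}$. Proposition \ref{ineq} gives
\begin{equation}\label{excess}
e(Z_i)\geq D-h .
\end{equation}
Together with Proposition \ref{fiber}, this proves the first statement.

Assume that $D\geq h+2$. By \eqref{excess} and Proposition \ref{fiber}, each $Z_i\cap N$ is different from $\{0\}$ and lies in exactly one of $E^+$ and $E^-$. Give $Y_i$ the corresponding sign. Let $C^+$ be the union of the components with sign $+$, and $C^-$ the union of those with sign $-$.

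We claim that only one sign occurs. Otherwise we apply Theorem \ref{conn} to the cone $W$, the single equation $\varepsilon=0$, and the decomposition $C=C^+\cup C^-$. We obtain
$$
\dim(C^+\cap C^-)\geq(D+1)-1-1\geq h+1 .
$$
So there are components $Y_i$ and $Y_j$ of opposite signs, and an irreducible cone $Y\subset Y_i\cap Y_j$ of dimension at least $h+1$. Let $Z=\overline{\pi(Y)}$. Proposition \ref{ineq} gives $e(Z)\geq1$, and then Proposition \ref{fiber} gives $Z\cap N\neq\{0\}$. On the other hand,
$$
Z\cap N\subset(Z_i\cap N)\cap(Z_j\cap N)\subset E^+\cap E^-=\{0\}.
$$
This contradiction proves the claim.

By \eqref{image}, the set $V\cap N$ is the union of the sets $Z_i\cap N$. By the claim it lies in one of $E^+$ and $E^-$, and it is not $\{0\}$. This is the second statement. The third follows, because $\sigma$ and $\tau$ exchange $E^+$ and $E^-$.
\end{proof}

\section{Proofs of Theorems \ref{real} and \ref{complex}}\label{proofs}

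\begin{proof}[Proof of Theorem \ref{complex}]
By \eqref{five} and Theorem \ref{dich}, we have $\dim\LL\leq h+5+\lfloor d^2/4\rfloor$. Now \eqref{count} gives
$$
\codim\LL\geq\frac{d(d+1)}2-\left\lfloor\frac{d^2}4\right\rfloor=\left\lfloor\frac{(d+1)^2}4\right\rfloor .
$$
If $\LL$ is symmetric, then $\dim\LL\leq h+6$, which is the second bound.
\end{proof}

\begin{proof}[Proof of Theorem \ref{real}]
Let $\xi,\zeta$ be real coordinates on the plane, and put $x=\xi+i\zeta$, $y=\xi-i\zeta$. Then $\omega_0=d(\xi^2+\zeta^2)$, and a form $\eta\in A$ is real exactly when $\tau\eta=\eta$. Let $M_\R\subset M$ be the real algebraic set of fixed points of $\tau$.

A real form with a real center is brought into $\omega_0+M_\R$ by a real affine change of coordinates and a real constant factor. So $\M_\R(d)$ is the saturation of $\omega_0+M_\R$ under a real algebraic group of dimension $7$. In particular it is semialgebraic. The maps \eqref{torus} with $t=\bar s$ form a subgroup of real dimension $2$ which preserves $\omega_0+M_\R$. Hence
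$$
\dim_\R\M_\R(d)\leq\dim_\R M_\R+5 .
$$

The real dimension of $M_\R$ equals the complex dimension of its Zariski closure in $A$. This closure is contained in $M$. It is a cone, because $M_\R$ is invariant under $\eta\mapsto s*\eta$ for all real $s\neq0$. Let $V$ be one of its irreducible components. The set $V\cap M_\R$ is Zariski dense in $V$ and is fixed pointwise by $\tau$. Since $\tau$ is a homeomorphism for the Zariski topology, we get $\tau V=V$. Theorem \ref{dich} now gives $\dim V\leq h+1$. Therefore $\dim_\R\M_\R(d)\leq h+6$.

Conversely, the real polynomials of degree at most $d+1$ with a nondegenerate local minimum form a nonempty open set. Their differentials lie in $\M_\R(d)$ and depend on $h+5$ parameters. The theorem follows from \eqref{count}.
\end{proof}

A \emph{complex limit cycle} is a loop in a leaf whose holonomy is not the identity. The next statement needs no genericity assumption on the center and no knowledge of its first integral.

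\begin{corollary}\label{cycles}
Let $\omega\in\F(d)$ have a center, and put $r=\lfloor(d+1)^2/4\rfloor-2$. Choose $r$ distinct regular level curves of the local first integral, with levels sufficiently close to the critical one. Then there are arbitrarily small deformations of $\omega$ in $\F(d)$ which have a complex limit cycle near the vanishing cycle of each of these curves.
\end{corollary}

\begin{proof}
We may assume that $\omega=\omega_0+\eta_0$ with $\eta_0\in M$. Substitute $x=\rho e^{i\varphi}$, $y=\rho e^{-i\varphi}$, where $\rho$ is complex and $\varphi$ is real. The equation $\omega_0+\eta=0$ becomes $d\rho/d\varphi=O(\rho^2)$. Its return map $P_\eta(\rho)$, from $\varphi=0$ to $\varphi=2\pi$, is holomorphic in $(\eta,\rho)$ near $(\eta_0,0)$. It is the identity if and only if $\eta\in M$, see \cite{MM,IY}.

Let $\rho_1,\dots,\rho_r$ be initial points on the chosen level curves. The $r$ equations $P_\eta(\rho_i)=\rho_i$ define a germ of an analytic set at $\eta_0$, of codimension at most $r$ in $A$. By Theorem \ref{dich}, the codimension of $M$ in $A$ is at least $q-\lfloor d^2/4\rfloor=r+1$. So the germ is not contained in $M$. For $\eta$ in the germ and outside $M$, each $\rho_i$ is an isolated fixed point of $P_\eta$.
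\end{proof}

\section{Low degrees and sharpness}\label{examples}

For $d=2$, Dulac's four components have codimensions $3,3,3,4$ in $\F(2)$. So the Hamiltonian value is the correct one in Theorem \ref{real}. For $d=3$ the theorem leaves the values $5$ and $6$, and the experiments in \cite{Bo,BK} point to $6$, again the Hamiltonian value. We expect the codimension to be $d(d+1)/2$ for every $d$.

The term $+1$ in Theorem \ref{dich} cannot be removed by the present argument alone, because it is attained in a subfamily to which the argument applies unchanged. Let
$$
A'=\{a\,y\,dx+b\,x\,dy\mid a,b\in E\}
$$
be the space of perturbations which leave both axes invariant. Its real points correspond to the equations
\begin{equation}\label{kolm}
\dot z=iz\bigl(1+b(z,\bar z)\bigr),\qquad b\in E,
\end{equation}
which depend on $2q$ real parameters. For these equations the answer is exact.

\begin{proposition}
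The equations \eqref{kolm} with a center at the origin form a set of real dimension $q+1=d(d+1)/2$.
\end{proposition}

\begin{proof}
We have $A'=E\oplus J(E)$. Section \ref{limit} uses only that $B$ is an invariant complement of $E$ which contains $J(E)$. So Theorem \ref{dich} holds for cones in $M\cap A'$, with $h$ replaced by $\dim J(E)=q$. As in the proof of Theorem \ref{real}, it follows that $\dim_\R(M_\R\cap A')\leq q+1$.

For the opposite inequality, take a real number $\mu>1$ and a polynomial $g\in E$ with $\tau g=g$. The form $G\,du-\mu u\,dG$ lies in $\omega_0+(M_\R\cap A')$, since it has the first integral $xy/G^\mu$. A monomial $g_{ij}x^iy^j$ of $g$ contributes
$$
g_{ij}\,x^iy^j\bigl((1-\mu i)\,y\,dx+(1-\mu j)\,x\,dy\bigr)
$$
to this form. If $g_{10}\neq0$, the term with $(i,j)=(1,0)$ determines $\mu$, and then all the $g_{ij}$ are determined. So these forms depend on $q+1$ real parameters.
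\end{proof}

\end{document}
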